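\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\pmax}{p_{\max}}

\title{Divisors of Polynomial Values\\ as Large as the Argument}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F\in\Z[T]$ be irreducible of degree at least~$2$, and let $H_F(x,y,z)$ count the positive integers $n\le x$ for which $F(n)$ has a divisor in $(y,z]$. Ford and Qian found the order of magnitude of $H_F(x,y,2y)$ for $y\le x^{1-\eps}$. They conjectured that $H_F(x,x/2,x)$, the quantity studied by Erd\H os and Schinzel, has order $x(\log x)^{-\delta}(\log\log x)^{-3/2}$, where $\delta=0.086\ldots$ is the multiplication table constant. We prove this conjecture, and determine the order of $H_F(x,y,2y)$ for all large $y\le x$.
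\end{abstract}

\section{Introduction}

\textit{Throughout, $F\in\Z[T]$ is an irreducible polynomial of degree $d\ge2$, and all divisors are positive.}

\bigskip

Let $H(x,y,z)$ be the number of positive integers $n\le x$ with a divisor in $(y,z]$. Put
$$
\Phi(y)=\frac1{(\log y)^{\delta}(\log\log y)^{3/2}},\qquad
\delta=1-\frac{1+\log\log2}{\log2}=0.08607\ldots
$$
The following theorem~\cite{Fo08} lies behind the solution of Erd\H os's multiplication table problem.

\begin{theorem}[Ford]
For $10\le y\le\sqrt x$ we have $H(x,y,2y)\asymp x\Phi(y)$.
\end{theorem}

Now let $H_F(x,y,z)$ be the number of positive integers $n\le x$ such that $F(n)$ has a divisor in $(y,z]$. On average $F$ has one root modulo a prime, so one expects the same order of magnitude. Tenenbaum~\cite{Te90a} confirmed this for $y\le x^{1-\eps}$ up to a factor $(\log y)^{o(1)}$, and that factor was removed in \cite[Corollary~2]{FQ20}.

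\begin{theorem}[Ford, Qian]
\label{tfq}
Fix $\eps>0$. For $y_0(F,\eps)\le y\le x^{1-\eps}$ we have $H_F(x,y,2y)\asymp_{F,\eps}x\Phi(y)$.
\end{theorem}

This leaves out the case in which the function $H_F$ first appeared. Erd\H os~\cite{Er52} and Erd\H os and Schinzel~\cite{ES90} bounded the greatest prime factor of $\prod_{n\le x}F(n)$ from below in terms of $H_F(x,x/2,x)$, and this raised the problem of estimating the latter quantity. The best lower bound recorded for it is that of~\cite{Te90b}.

\begin{theorem}[Tenenbaum]
\label{tten}
As $x\to\infty$ we have
$$
H_F(x,x/2,x)\ge \frac{x}{(\log x)^{\log4-1+o(1)}}.
$$
\end{theorem}

The exponent $\log4-1=0.386\ldots$ is more than four times as large as~$\delta$. The following conjecture is made in the introduction of~\cite{FQ20}.

\begin{conjecture}[Ford, Qian]
\label{cfq}
For large $x$ we have $H_F(x,x/2,x)\asymp x\Phi(x)$.
\end{conjecture}

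The assumption $d\ge2$ cannot be dropped. Every $n\in(x/2,x]$ divides itself, so $H(x,x/2,x)\asymp x$. Modulo numbers well below~$x$, however, the values of $F$ are distributed just as evenly as those of a linear polynomial. A proof of the conjecture should therefore use information on moduli exceeding~$x$.

Such information has recently become available in every degree. Lee~\cite{Le26} and, independently, Hu~\cite{Hu26} (for $d\ge3$; see \cite[Remark~1.2]{Le26}) showed that $F(n)$ has a prime factor greater than $n^{1+c}$ for a positive proportion of~$n$. Earlier results of this strength concerned low degrees; see, for instance, Hooley~\cite{Ho67} and Heath-Brown~\cite{HB01}. Lee counts the divisors of $F(n)$ that are slightly larger than~$x$ and have one particular shape: a prime of size about $x^{2d/(d^2+d+2)}$ times $d^2-d+2$ smaller primes. Divisors of a chosen shape are well suited to lower bounds. For the upper bound in Conjecture~\ref{cfq} we cannot choose, and we have to deal even with divisors having a prime factor of size $x^{1-o(1)}$.

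We show that a single prime factor of moderate size is enough, whatever the rest of the divisor looks like. This leads to our main theorem.

\begin{theorem}
\label{tmain}
There exists $\eta=\eta(d)>0$ such that, for $x\ge2$ and $y\ge y_0(F)$,
\begin{align}
\label{eup}
H_F(x,y,2y)&\ll_F x\Phi(y)\qquad\text{if } y\le x(\log x)^{9/10},\\
\label{elow}
H_F(x,y,2y)&\gg_F x\Phi(y)\qquad\text{if } y\le x^{1+\eta}.
\end{align}
In particular, $H_F(x,y,2y)\asymp_F x\Phi(y)$ for $y_0(F)\le y\le x$, and Conjecture~\ref{cfq} is true.
\end{theorem}

Ford and Qian also suggest, more tentatively, that the same order might persist up to $y=x^{d-\eps}$. We do not prove this.

\subsubsection*{Plan of the article}
Section~\ref{snota} fixes the notation. Section~\ref{sfq} collects what we need from the work of Ford and Qian, and locates the step that breaks down when $y$ is close to~$x$.

The new estimate is in Section~\ref{sbias}: it counts the solutions of $F(n)\equiv0$ to moduli larger than~$x$. It rests on a lemma about exponential sums, which is proved in Section~\ref{skey}. Both halves of Theorem~\ref{tmain} are deduced in Section~\ref{smain}.

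\section{Notation and Conventions}
\label{snota}

We observe the following conventions.
\begin{itemize}
\item The letters $p$ and $\ell$ stand for primes, and $a,b,f,m,n$ for positive integers.
\item Implied constants, and the meaning of ``large'', depend only on~$F$ unless we say otherwise.
\item We write $e(\theta)=e^{2\pi i\theta}$. In a congruence modulo~$\ell$, or in a fraction with denominator~$\ell$, a bar over an integer denotes its inverse modulo~$\ell$.
\end{itemize}

The number of divisors of $a$ is $\tau(a)$, and its greatest prime factor is $\pmax(a)$, with $\pmax(1)=1$. We also denote by
\begin{itemize}
\item $\rho(m)$ the number of roots of $F$ modulo~$m$;
\item $\xi(a)$ the product $\prod_{p\mid a}(1+2d/p)$;
\item $\cS(z)$ the set of square-free numbers all of whose prime factors lie in $(2d,z]$;
\item $\tau^+(a)$ the number of intervals $(2^{j-1},2^j]$, $j\ge0$, containing a divisor of~$a$.
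\end{itemize}

Any dilate of an interval $(2^{j-1},2^j]$ meets at most two such intervals. Hence
\begin{equation}
\label{etau}
\tau^+(ab)\le2\tau(b)\tau^+(a).
\end{equation}
We have $\Phi(y_1)\asymp\Phi(y_2)$ whenever $y_1,y_2\ge10$ and $\log y_1\asymp\log y_2$. Since $\delta<1$, we also have
\begin{equation}
\label{ephi}
\sum_{10\le2^j\le y}\Phi(2^j)\ll\Phi(y)\log y\qquad(y\ge10).
\end{equation}

\section{The Argument of Ford and Qian}
\label{sfq}

We begin with four standard properties of the function~$\rho$.

\renewcommand{\theenumi}{\textbf{\Alph{enumi}}}
\renewcommand{\labelenumi}{\theenumi}
\begin{enumerate}
\item\label{irho}
\textit{The function $\rho$ is multiplicative, $\rho(p)\le d$ and $\rho(p^\nu)\ll1$. In particular, $\rho(m)\ll_\eps m^\eps$.}

\item\label{imert}
\textit{We have $\sum_{p\le y}\rho(p)/p=\log\log y+C_F+O((\log y)^{-2})$ for $y\ge2$.}

\item\label{imean}
\textit{For $y\ge2$ we have $\sum_{m\le y}\rho(m)\tau(m)^2\ll y(\log y)^3$ and, uniformly in the set of primes~$\cP$,}
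$$
\sum_{\substack{m\le y\\ p\mid m\Rightarrow p\in\cP}}\rho(m)\ll\frac y{\log y}\exp\Biggl(\sum_{p\le y,\ p\in\cP}\frac{\rho(p)}p\Biggr).
$$

\item\label{isieve}
\textit{There is a constant $K_0=K_0(F)\ge1$ with the following property. Let $z\ge2$, let $P\in\cS(z)$ and put $V=\prod_{p\mid P}(1-\rho(p)/p)$. Then there are weights $\lambda^\pm(f)\in[-1,1]$, supported on the divisors $f\le z^{K_0}$ of~$P$, such that}
$$
\sum_{f\mid k}\lambda^-(f)\le 1_{\gcd(k,P)=1}\le\sum_{f\mid k}\lambda^+(f)\quad(k\in\Z),\qquad
\frac V2\le\sum_f\frac{\lambda^\pm(f)\rho(f)}f\le2V.
$$
\end{enumerate}

For \ref{irho} and \ref{imert} see \cite[(2.1) and Lemma~2.1]{FQ20}. Property~\ref{imean} follows from these and the usual upper bound for sums of non-negative multiplicative functions \cite[Theorem~III.3.5]{Te15}. Property~\ref{isieve} is the fundamental lemma of the sieve \cite[Lemma~6.3]{IK04}.

The factor $\Phi$ enters through the sum
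$$
S(z)=\sum_{a\in\cS(z)}\frac{\rho(a)\tau^+(a)}a,
$$
which is non-decreasing in~$z$. The next lemma is contained in substance in \cite[Sections~3 and~4]{FQ20}, where a continuous version of $\tau^+$ is used. To have exactly the form we need, we deduce it from Theorem~\ref{tfq}.

\begin{lemma}
\label{lsum}
There is a constant $K=K(F)\ge K_0$ such that, for large~$z$,
\begin{gather}
\label{erankin}
\sum_{\pmax(a)\le z}\frac{\rho(a)\xi(a)\tau^+(a)}a\,a^{2/\log z}\ll S(z),\\
\label{etrunc}
\sum_{a\in\cS(z),\ a\le z^K}\frac{\rho(a)\tau^+(a)}a\ge\frac12S(z),\\
\label{eorder}
S(z)\asymp\Phi(z)(\log z)^2.
\end{gather}
\end{lemma}

\begin{proof}
Let $g(a)=\rho(a)/a$ for $a\in\cS(z)$, and let $G(a)=\rho(a)\xi(a)a^{-1+2/\log z}$ when $\pmax(a)\le z$. Both functions are zero elsewhere. Define a multiplicative function $\kappa\ge0$ by $\kappa(p)=G(p)-g(p)$ and $\kappa(p^\nu)=G(p^\nu)$ for $\nu\ge2$. Checking prime powers, we see that $G$ is at most the Dirichlet convolution $g*\kappa$. By~\eqref{etau}, the sum in~\eqref{erankin} is then at most $2S(z)\sum_b\kappa(b)\tau(b)$. For $p\le z$ we have
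$$
\kappa(p)\ll\frac1{p^2}+\frac{\log p}{p\log z},\qquad \kappa(p^\nu)\ll p^{-2\nu/3}\quad(\nu\ge2),
$$
so that $\sum_b\kappa(b)\tau(b)\ll1$. This proves~\eqref{erankin}.

Writing $\log a=\sum_{p\mid a}\log p$ for square-free~$a$ and using~\eqref{etau} again, we get
$$
\sum_ag(a)\tau^+(a)\log a\le4S(z)\sum_{p\le z}\frac{d\log p}p\ll S(z)\log z.
$$
This gives~\eqref{etrunc} if $K$ is large enough.

Let $\Delta_j$ be the density of the periodic set of those $n$ for which $F(n)$ has a divisor in $(2^{j-1},2^j]$. Letting $x\to\infty$ in Theorem~\ref{tfq}, we find that $\Delta_j\asymp\Phi(2^j)$ for large~$j$. For $a\in\cS(z)$, consider the $n$ such that the primes of $(2d,z]$ dividing $F(n)$ are exactly those dividing~$a$. These sets are disjoint, and by~\ref{imert} they have density $\gg g(a)/\log z$. So \eqref{etrunc} and~\eqref{ephi} give
$$
\frac{S(z)}{\log z}\ll\sum_{2^{j-1}<z^K}\Delta_j\ll\Phi(z)\log z.
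$$

For the opposite inequality, choose $u$ at random in $\prod_{p\le z}\Z_p$ according to Haar measure. The number $\prod_{p\le z}p^{v_p(F(u))}$ is almost surely finite. It takes a given value $a$ with probability at most
$$
\frac{\rho(a)}a\prod_{2d<p\le z,\ p\nmid a}\Bigl(1-\frac{\rho(p)}p\Bigr)\ll\frac{\rho(a)\xi(a)}{a\log z}.
$$
If $2^j\le z$, it has a divisor in $(2^{j-1},2^j]$ with probability~$\Delta_j$. Taking the expectation of $\tau^+$ and applying~\eqref{erankin}, we obtain
$$
\Phi(z)\log z\ll\sum_{\sqrt z\le2^j\le z}\Delta_j\ll\frac{S(z)}{\log z}.
$$
This completes the proof of~\eqref{eorder}.
\end{proof}

Let us describe informally how $S(z)$ is linked to $H_F$ in~\cite{FQ20}. Let $a$ be the part of $F(n)$ made of the primes up to~$z$. A divisor of $F(n)$ in $(y,2y]$ has the form $a'b$, where $a'\mid a$ and $b$ has only large prime factors. Given~$a$, the number $b$ is confined to about $\tau^+(a)$ dyadic intervals. One then counts the $n$ with $ab\mid F(n)$, removing the other small primes by~\ref{isieve}. This involves the moduli $abf$, which exceed $y$ by a power of~$z$. They can be kept below~$x$ when $y\le x^{1-\eps}$, but not when $y=x/2$.

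We shall single out one prime factor $\ell$ of the divisor, and cut $a$ and $f$ down to a small power of~$\ell$. The modulus becomes $m\ell$ with $m\le x\ell^{c-1}$, for a small $c>0$. It can still exceed~$x$, but the error terms will cancel when we sum over~$\ell$.

\section{Biased and Unbiased Moduli}
\label{sbias}

In this section $x$ is large, and
$$
w_0=\exp\bigl((\log x)^{1/100}\bigr).
$$
Given a set $\cL$ of primes in an interval $(N,2N]$, we put
$$
E(m)=\sum_{\ell\in\cL,\ \ell\nmid m}\Bigl(\bigl|\{n\le x: m\ell\mid F(n)\}\bigr|-\frac{\rho(m\ell)}{m\ell}\,x\Bigr).
$$

\begin{proposition}
\label{plevel}
There exists $c=c(d)\in(0,1/100)$ such that, for $w_0/2\le N\le x^c$ and any set $\cL$ of primes in $(N,2N]$,
$$
\sum_{m\le xN^{c-1}}\tau(m)^2|E(m)|\ll xN^{-c}.
$$
\end{proposition}

Nothing is assumed here about the factorization of~$m$. The proposition will follow from a bound for exponential sums.

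\begin{lemma}
\label{lkey}
There exists $c_0=c_0(d)\in(0,1/(8d))$ with the following property. Let $M$ be large and $(\log M)^{10}\le N\le M^{c_0}$. Let $\cL$ be a set of primes in $(N,2N]$, let $s_\ell$ $(\ell\in\cL)$ be any integers, and let $h$ be an integer with $1\le h\le N$. Call $m\in(M,2M]$ \emph{biased} if there is an integer $r$ such that $|r|\le M^3$, $m\mid F(r)$ and
\begin{equation}
\label{ebias}
\Biggl|\sum_{\ell\in\cL,\ \ell\nmid m}e\Bigl(\frac{h(s_\ell-r)\overline m}\ell\Bigr)\Biggr|>N^{1-c_0}.
\end{equation}
Then at most $M^{1-c_0}$ integers $m\in(M,2M]$ are biased.
\end{lemma}

We take this lemma for granted until Section~\ref{skey}.

\subsection{Proof of Proposition~\ref{plevel}}

Put $c=c_0/10$ and $\sigma(\theta)=\{\theta\}-1/2$. Let $m\le xN^{c-1}$, and let $r\in[1,m]$ satisfy $m\mid F(r)$. The integers $n\le x$ congruent to $r$ modulo $m$ are the $r+mt$ with $0\le t<t_0$, where $t_0$ is an integer and $t_0=x/m+O(1)$. Put $r'=r+mt_0$, so that $r'\le2x$ and $m\mid F(r')$.

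Let $\ell\nmid m$ and let $s$ be a root of $F$ modulo~$\ell$. Then $r+mt\equiv s\pmod\ell$ if and only if $t\equiv(s-r)\overline m\pmod\ell$. The number of such $t\in[0,t_0)$ is exactly
$$
\frac{t_0}\ell+\sigma\Bigl(\frac{(s-r')\overline m}\ell\Bigr)-\sigma\Bigl(\frac{(s-r)\overline m}\ell\Bigr).
$$
Summing over $r$, $\ell$ and $s$, we find
\begin{equation}
\label{esaw}
E(m)=\sum_r\ \sum_{\ell\in\cL,\ \ell\nmid m}\ \sum_s\Biggl(\sigma\Bigl(\frac{(s-r')\overline m}\ell\Bigr)-\sigma\Bigl(\frac{(s-r)\overline m}\ell\Bigr)\Biggr)+O(\rho(m)).
\end{equation}
In particular, $E(m)\ll\rho(m)N$. By~\ref{imean}, the $m\le\sqrt x$ contribute $O(\sqrt xN(\log x)^3)$, which is acceptable.

Cover the remaining $m$ by intervals $(M,2M]$ with $M=2^i\sqrt x\le x$ and $i\ge0$. Then $(\log M)^{10}\le N\le M^{c_0}$ and $r,r'\le M^3$. Since $\rho(\ell)\le d$, the pairs $(\ell,s)$ can be divided into $d$ families, none of which contains two pairs with the same~$\ell$. Apply Lemma~\ref{lkey} to each family and each $h\le N^{c_0}$.

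At most $dN^{c_0}M^{1-c_0}$ integers $m\in(M,2M]$ are biased for one of these choices. As $\rho(m)\tau(m)^2\ll M^{c_0/2}$, they contribute altogether
$$
\ll\sum_MN^2M^{1-c_0/2}\ll N^2x^{1-5c}\ll xN^{-c}.
$$

For the other $m$ we use the inequalities of Koksma and Erd\H os--Tur\'an \cite[Chapter~2]{KN74}. Together they give, for real $\theta_1,\dots,\theta_L$ and $H\ge1$,
$$
\sum_{i\le L}\sigma(\theta_i)\ll\frac LH+\sum_{1\le h\le H}\frac1h\Biggl|\sum_{i\le L}e(h\theta_i)\Biggr|.
$$
We apply this in~\eqref{esaw} with $H=N^{c_0}$, for each family and for each of $r,r'$. The result is $E(m)\ll\rho(m)N^{1-c_0}\log N$. By~\ref{imean}, these $m$ contribute
$$
\ll xN^{c-c_0}(\log x)^4\ll xN^{-c}.
$$
The proposition is proved.\qed

\subsection{Inserting the Sieve}

From now on $c$ is the constant of Proposition~\ref{plevel} and $K$ is that of Lemma~\ref{lsum}. Put
$$
V(a,z)=\prod_{2d<p\le z,\ p\nmid a}\Bigl(1-\frac{\rho(p)}p\Bigr).
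$$
By \ref{irho} and~\ref{imert},
\begin{equation}
\label{ev}
\frac1{\log z}\ll V(a,z)\ll\frac{\xi(a)}{\log z}\qquad(z\ge2).
\end{equation}

\begin{corollary}
\label{csieve}
Let $N$ and $\cL$ be as in Proposition~\ref{plevel}, and let $2\le z\le N$. Let $\cW$ be a set of coprime pairs $(a,b)$ such that $b$ has no prime factor $\le z$ and
\begin{equation}
\label{esize}
abz^K\le xN^{c-1}.
\end{equation}
Let $R$ be the number of quadruples $(n,a,b,\ell)$ with
$$
n\le x,\qquad(a,b)\in\cW,\qquad\ell\in\cL,\qquad\ell\nmid ab,\qquad ab\ell\mid F(n),
$$
such that every prime of $(2d,z]$ dividing $F(n)$ divides~$a$. Then
$$
\tfrac12X-O(xN^{-c})\le R\le2X+O(xN^{-c}),
$$
where
$$
X=x\sum_{(a,b)\in\cW}\frac{\rho(a)\rho(b)}{ab}V(a,z)\sum_{\ell\in\cL,\ \ell\nmid ab}\frac{\rho(\ell)}\ell.
$$
\end{corollary}

\begin{proof}
For each $a$, apply~\ref{isieve} to $k=F(n)$, taking for $P$ the product of the primes of $(2d,z]$ not dividing~$a$. Every $f\mid P$ is coprime to $ab\ell$. Hence $R$ lies between the two sums
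$$
\sum_{(a,b)\in\cW}\sum_f\lambda^\pm(f)\Biggl(x\,\frac{\rho(a)\rho(b)\rho(f)}{abf}\sum_{\ell\in\cL,\ \ell\nmid ab}\frac{\rho(\ell)}\ell+E(abf)\Biggr).
$$
The main terms lie between $X/2$ and $2X$. A given $m$ equals $abf$ for at most $\tau(m)^2$ triples, so Proposition~\ref{plevel} bounds the error terms.
\end{proof}

\section{Proof of Lemma~\ref{lkey}}
\label{skey}

We use two ideas from Lee's paper \cite[Section~3]{Le26}. One is his parametrization of the roots of~$F$. The other is to sort the terms of a sum into classes on which an intractable factor is constant, before applying Cauchy's inequality and differencing. In~\cite{Le26} this requires the modulus to contain a very large smooth factor. We have only the small prime~$\ell$, and we shall create the smooth factor by raising the sum~\eqref{ebias} to a high power.

\subsection{Short Sums to a Smooth Modulus}

The following lemma is a version of the $q$-analogue of van der Corput's method, as in Graham and Ringrose~\cite{GR90} and Heath-Brown~\cite{HB01}. We give the proof because our moduli have an unbounded number of prime factors.

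Call $\psi:\Z\to\mathbb C$ a \textit{rational phase modulo~$\ell$} if there are non-zero $U,W\in\F_\ell[T]$, with $\deg U<\deg W=d$, such that $\psi(t)=e(U(t)\overline{W(t)}/\ell)$ when $W(t)\ne0$ in~$\F_\ell$, and $\psi(t)=0$ otherwise.

\begin{lemma}
\label{lvdc}
For every positive integer $C$ there is $c_1=c_1(C)\in(0,1)$ with the following property. Let $B\ge2$, and let $Q\le B^C$ be square-free, with all prime factors at most $B^{1/8}$ and large in terms of $C$ and~$d$. For $\ell\mid Q$ let $\psi_\ell:\Z\to\mathbb C$ be $\ell$-periodic, with $|\psi_\ell|\le1$. Assume that $Q$ has a divisor $Q_0\ge B^{1/8}$ such that $\psi_\ell$ is a rational phase for every $\ell\mid Q_0$. Then
$$
\sum_{|t|\le B}\ \prod_{\ell\mid Q}\psi_\ell(t)\ll_{C,d}B^{1-c_1}.
$$
\end{lemma}

\begin{proof}
Removing primes from $Q_0$, we may assume that $B^{1/8}\le Q_0\le B^{1/4}$. Put $J=3C+1$. Grouping the other primes greedily, we write $Q=Q_0Q_1\cdots Q_J$ with $1\le Q_i\le B^{1/2}$. Let $\Psi_i=\prod_{\ell\mid Q_i}\psi_\ell$.

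Shift $t$ by $h_1Q_1+\dots+h_JQ_J$ and average over the integers $0\le h_i<Q_0$. Denoting averages by~$\E$, we see that our sum equals
\begin{equation}
\label{eshift}
\sum_{|t|\le B}\E_{h_1,\dots,h_J}\prod_{i=0}^J\Psi_i(t+h_1Q_1+\dots+h_JQ_J)+O_C(B^{3/4}).
\end{equation}
Fix~$t$. For $i\ge1$ the factor $\Psi_i$ does not depend on $h_i$, so one application of Cauchy's inequality removes it while doubling the variable~$h_i$. Doing this for $i=1,\dots,J$ (this is Gowers's box norm inequality), we bound the $2^J$-th power of the absolute value of the average in~\eqref{eshift} by
$$
\E_{h^{(0)},h^{(1)}}\prod_{\epsilon\in\{0,1\}^J}\mathcal C^{|\epsilon|}\Psi_0\Bigl(t+\sum_{i=1}^Jh_i^{(\epsilon_i)}Q_i\Bigr).
$$
Here $\mathcal C$ is complex conjugation and $|\epsilon|=\sum_i\epsilon_i$. Put $v_0=t+\sum_ih_i^{(0)}Q_i$ and $v_i=(h_i^{(1)}-h_i^{(0)})Q_i$. As $Q_1,\dots,Q_J$ are coprime to $Q_0$, the vector $(v_0,\dots,v_J)$ is uniformly distributed modulo~$Q_0$. By the Chinese Remainder Theorem, the last average is the product over $\ell\mid Q_0$ of
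\begin{equation}
\label{elocal}
\E_{v\in\F_\ell^J}\ \E_{v_0\in\F_\ell}\prod_{\epsilon\in\{0,1\}^J}\mathcal C^{|\epsilon|}\psi_\ell(v_0+\epsilon\cdot v).
\end{equation}

The function $U/W$ defining $\psi_\ell$ is non-zero and vanishes at infinity, so it has a pole $\omega$ in the algebraic closure of~$\F_\ell$. For all but a proportion at most $2^Jd/\ell$ of the vectors~$v$, we have $W(\omega+\epsilon\cdot v)\ne0$ for every $\epsilon\ne0$. For these $v$ the rational function
$$
\sum_\epsilon(-1)^{|\epsilon|}\frac{U(T+\epsilon\cdot v)}{W(T+\epsilon\cdot v)}
$$
still has a pole at~$\omega$. It is thus non-constant, of degree at most $2^Jd<\ell$. Weil's bound for exponential sums with such a rational function (see~\cite{Bo66}) shows that the average over $v_0$ is $O_{C,d}(\ell^{-1/2})$; the at most $2^Jd$ values of $v_0$ at which a factor vanishes do not affect this.

So \eqref{elocal} is $O_{C,d}(\ell^{-1/2})$, and hence at most $\ell^{-1/4}$ in absolute value. The product over $\ell\mid Q_0$ is at most $B^{-1/32}$, and the lemma follows with $c_1=2^{-J-5}$.
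\end{proof}

From now on $c_1$ is the constant corresponding to $C=3d(4d+25)$. It depends only on~$d$. We shall prove Lemma~\ref{lkey} with
\begin{equation}
\label{eczero}
c_0=\frac{c_1}{4d(8d+51)}.
\end{equation}

\subsection{Arranging the Moduli in Lines}

Here we follow \cite[Lemma~3.1]{Le26}, which treats prime moduli. Let $A$ be the leading coefficient of~$F$, and let $\alpha$ be a root of the monic irreducible polynomial $A^{d-1}F(T/A)\in\Z[T]$. Put $B=(2M)^{1/d}$.

For every biased $m$ fix an integer $r$ as in the definition. There is a ring homomorphism $\phi:\Z[\alpha]\to\Z/m\Z$ with $\phi(\alpha)=Ar$. More than $B^d\ge m$ elements of $\Z[\alpha]$ have all their coordinates, in the basis $1,\alpha,\dots,\alpha^{d-1}$, in $[0,B]$. Two of them have the same image, so $\ker\phi$ contains a non-zero element $t-\gamma$ with
$$
\gamma=g_1\alpha+\dots+g_{d-1}\alpha^{d-1},\qquad t,g_i\in\Z\cap[-B,B].
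$$
Let $\chi(T)=\mathrm{Norm}_{\Q(\alpha)/\Q}(T-\gamma)\in\Z[T]$, a monic polynomial of degree~$d$. Applying $\phi$ to $\chi(\gamma)=0$ gives $m\mid\chi(t)$. Moreover, $0<|\chi(t)|\ll B^d\ll m$. Hence
\begin{equation}
\label{ej}
\chi(t)=jm,\qquad j\in\Z,\quad 0<|j|\ll1.
\end{equation}
We attach one such triple $(\gamma,j,t)$ to every biased~$m$. By~\eqref{ej}, it determines~$m$.

Let $\Delta$ be the determinant of $1,\gamma,\dots,\gamma^{d-1}$ in our basis. It is a polynomial in $g_1,\dots,g_{d-1}$, equal to $1$ at $\gamma=\alpha$. So $\Delta=0$ for only $O(B^{d-2})$ of our~$\gamma$, and these account for $O(B^{d-1})$ biased~$m$.

Now fix one of the $O(B^{d-1})$ pairs $(\gamma,j)$ with $\Delta\ne0$. Let $\cT$ be the set of $t$ for which $(\gamma,j,t)$ is attached to a biased~$m$. We are going to show that
\begin{equation}
\label{egoal}
|\cT|\ll B^{1-c_1/2}M^{(8d+50)c_0}.
\end{equation}

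By Cramer's rule, $\Delta\alpha=P(\gamma)$ for some $P\in\Z[T]$ of degree less than~$d$, where $\Delta$ and the coefficients of $P$ are $O(B^{d(d-1)/2})$. The polynomial $P$ is not constant, because $\alpha$ is irrational. This is where we use the assumption $d\ge2$. Put $q=A\Delta$, and note that $\chi$, $P$ and $q$ do not depend on~$t$.

Let $t\in\cT$, with its $m$ and~$r$. Applying $\phi$ to $\Delta\alpha=P(\gamma)$, we obtain
\begin{equation}
\label{eu}
qr=P(t)+mu_t,\qquad u_t\in\Z.
\end{equation}
All we need to know about $u_t$ is its size. Since $q\ll M^{(d-1)/2}$, $P(t)\ll M^{(d+1)/2}$, $|r|\le M^3$ and $h\le m$, we have
\begin{equation}
\label{eusize}
|hu_t|\le M^{d+3}
\end{equation}
for large~$M$.

Remove from $\cL$ the $O(\log M)$ primes that divide $q$ or the leading coefficient of~$P$, and call the remaining set~$\cL'$. Let $\ell\in\cL'$. Then $\ell\nmid hj$, and $\ell\mid m$ if and only if $\ell\mid\chi(t)$. If $\ell\nmid m$, then \eqref{ej} and~\eqref{eu} give
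$$
h(s_\ell-r)\overline m\equiv hj\bigl(qs_\ell-P(t)\bigr)\overline{q\chi(t)}-hu_t\overline q\pmod\ell.
$$
The reduction of $P$ modulo $\ell$ is not constant. Hence $U=hj(qs_\ell-P)$ and $W=q\chi$ define a rational phase $\psi_\ell$ modulo~$\ell$. Put $\theta_\ell=\overline q/\ell\in\R/\Z$. Then~\eqref{ebias} implies
\begin{equation}
\label{eline}
\Biggl|\sum_{\ell\in\cL'}e(-hu_t\theta_\ell)\psi_\ell(t)\Biggr|\ge\frac12N^{1-c_0}\ge N^{1-2c_0}\qquad(t\in\cT).
\end{equation}

\subsection{Getting Rid of $u_t$}

Let $k$ be the least integer with $N^k\ge M^{4d+24}$. Then $k\ll\log M$, and
\begin{equation}
\label{ek}
N^k\le M^{4d+25},\qquad 2k\le N^{1/8}.
\end{equation}
Let $\Omega=(\cL')^k$, so that $|\Omega|\le N^k$. For $\bl=(\ell_1,\dots,\ell_k)\in\Omega$ put
$$
\theta_{\bl}=\theta_{\ell_1}+\dots+\theta_{\ell_k},\qquad\psi_{\bl}=\psi_{\ell_1}\cdots\psi_{\ell_k}.
$$
Cut $\R/\Z$ into $L=\lceil M^{d+4}\rceil$ equal arcs, and divide $\Omega$ into classes $\Omega_1,\dots,\Omega_L$ according to the arc containing $\theta_{\bl}$. The classes do not depend on~$t$. By~\eqref{eusize}, for each $t\in\cT$ the factor $e(-hu_t\theta_{\bl})$ is constant on every class up to an error $O(1/M)$.

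We raise~\eqref{eline} to the power $k$, sum over $t\in\cT$, and extend the sum to all $|t|\le B$. This gives
\begin{equation}
\label{efrozen}
|\cT|N^{(1-2c_0)k}\ll\sum_{\nu=1}^L\ \sum_{|t|\le B}\Biggl|\sum_{\bl\in\Omega_\nu}\psi_{\bl}(t)\Biggr|+\frac{BN^k}M.
\end{equation}
We do not know how the tuples are distributed among the classes. It will be enough that there are far more tuples than classes.

\subsection{Related and Unrelated Tuples}

Let $\bl,\bl'\in\Omega$. Call a prime \textit{lonely} if it occurs exactly once in $\bl'$ and does not occur in~$\bl$. Say that $\bl'$ is \textit{related} to $\bl$ if there are fewer than $k/4$ lonely primes.

If $\bl'$ is related to $\bl$, then at most $(k+k/4)/2=5k/8$ distinct primes occur in $\bl'$ and not in~$\bl$. Such an $\bl'$ is specified by a list of $\lfloor5k/8\rfloor$ primes of~$\cL'$, followed by a choice, for each entry, of a prime from this list or from~$\bl$. By~\eqref{ek}, the number of tuples related to a given $\bl$ is therefore at most
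$$
N^{5k/8}(2k)^k\le N^{3k/4}.
$$

Suppose that $\bl'$ is not related to~$\bl$. Let $Q$ be the product of the distinct primes occurring in $\bl$ or $\bl'$, and $Q_0$ the product of the lonely primes. Then
$$
Q\le(2N)^{2k}\le N^{3k}\le B^{3d(4d+25)},\qquad Q_0\ge N^{k/4}\ge B^{1/8},\qquad 2N\le B^{1/8}.
$$
The function $\psi_{\bl}\overline{\psi_{\bl'}}$ is a product of $\ell$-periodic functions bounded by~$1$, one for each $\ell\mid Q$. At a lonely prime the factor is the complex conjugate of $\psi_\ell$, which is again a rational phase. Lemma~\ref{lvdc} yields
$$
\sum_{|t|\le B}\psi_{\bl}(t)\overline{\psi_{\bl'}(t)}\ll B^{1-c_1}.
$$

\subsection{Completing the Proof}

Apply Cauchy's inequality to the sum over $t$ in~\eqref{efrozen}, and expand the square. Estimating the related pairs trivially, we get
$$
\sum_{|t|\le B}\Biggl|\sum_{\bl\in\Omega_\nu}\psi_{\bl}(t)\Biggr|\ll B|\Omega_\nu|^{1/2}N^{3k/8}+B^{1-c_1/2}|\Omega_\nu|.
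$$
We have $\sum_\nu|\Omega_\nu|\le N^k$ and $\sum_\nu|\Omega_\nu|^{1/2}\le(LN^k)^{1/2}$. Also $L^{1/2}N^{-k/8}\ll1/M$, by the choice of~$k$. Hence~\eqref{efrozen} becomes
$$
|\cT|N^{-2c_0k}\ll B/M+B^{1-c_1/2}\ll B^{1-c_1/2}.
$$
In view of~\eqref{ek}, this proves~\eqref{egoal}.

Summing over the pairs $(\gamma,j)$ and adding the contribution of $\Delta=0$, we find that the number of biased $m$ is
$$
\ll B^{d-c_1/2}M^{(8d+50)c_0}\ll M^{1-c_1/(2d)+(8d+50)c_0}.
$$
By~\eqref{eczero}, the last exponent is less than $1-2c_0$. Lemma~\ref{lkey} follows for large~$M$.\qed

\section{Proof of Theorem~\ref{tmain}}
\label{smain}

Theorem~\ref{tfq} covers the range $y\le\sqrt x$. We may therefore assume that $x$ is large and $y>\sqrt x$. In the ranges of Theorem~\ref{tmain} we then have $\Phi(y)\asymp\Phi(x)$.

\subsection{The Lower Bound}

We use square-free divisors with one dominant prime factor. Since $F(n)$ has boundedly many large prime factors, each $n$ will be counted boundedly often. This way of controlling repetitions is used in \cite[Section~3]{FQ20} and, for divisors close to~$x$, by Bilu and Luca \cite[Section~6]{BL17}.

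Put $\eta=c^2/4$ and $z=x^{c^2/(16K)}$, and assume that $y\le x^{1+\eta}$. Let $N\in[x^{c/2},x^c]$ be a power of~$2$, and let $\cL$ be the set of primes in $(N,\sqrt2N]$. Let $\cW$ consist of the pairs $(a,b)$ such that $a\in\cS(z)$, $a\le z^K$, and $b$ is a prime with
\begin{equation}
\label{eblow}
\frac y{a'N}<b\le\frac{\sqrt2\,y}{a'N}\qquad\text{for some } a'\mid a.
\end{equation}
Then $b>x^{1/3}>2N$ and $N>z$, so $a$, $b$ and any $\ell\in\cL$ are pairwise coprime. Condition~\eqref{esize} holds because
$$
abz^K\le\sqrt2\,x^{1+3c^2/8}/N\qquad\text{and}\qquad N^c\ge x^{c^2/2}.
$$

The number $a$ has at least $\tau^+(a)/2$ divisors any two of which differ by a factor greater than~$2$. The corresponding intervals~\eqref{eblow} are disjoint. By~\ref{imert},
$$
\sum_{b:\ (a,b)\in\cW}\frac{\rho(b)}b\gg\frac{\tau^+(a)}{\log x},\qquad\sum_{\ell\in\cL}\frac{\rho(\ell)}\ell\gg\frac1{\log x}.
$$
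Together with \eqref{ev}, \eqref{etrunc} and~\eqref{eorder}, this shows that in Corollary~\ref{csieve}
$$
X\gg\frac{xS(z)}{(\log x)^3}\gg\frac{x\Phi(x)}{\log x}.
$$
The error term there is $O(x^{1-c^2/2})$, so $R\gg x\Phi(x)/\log x$. There are $\gg\log x$ choices of~$N$, and $\ell$ determines~$N$. We thus obtain $\gg x\Phi(x)$ distinct quadruples $(n,a,b,\ell)$.

For each of them, $F(n)$ has the divisor $a'b\ell\in(y,2y]$. A given $n$ occurs in only $O(1)$ quadruples. Indeed, $a$ is the product of the primes of $(2d,z]$ dividing $F(n)$, while $b$ and $\ell$ are prime factors of $F(n)$ exceeding $x^{c/2}$, and $0<|F(n)|\ll x^d$. This proves~\eqref{elow}.

\subsection{The Upper Bound: Two Small Sets}

Assume now that $y\le x(\log x)^{9/10}$. Recall that $w_0=\exp((\log x)^{1/100})$, and put
$$
w=x^c,\qquad Y=(\log x)^2.
$$
We discard the integers $n\le x$ of the following two kinds.

\renewcommand{\theenumi}{\roman{enumi}}
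\renewcommand{\labelenumi}{(\theenumi)}
\begin{enumerate}
\item\label{ipower}
$F(n)$ is divisible by a prime power $p^\nu>Y$ with $\nu\ge2$ and $p\le w$.
\item\label{igap}
$F(n)$ has a divisor $D\in(y,2y]$ with no prime factor in $(w_0,w]$.
\end{enumerate}

In (\ref{ipower}) we may take the least admissible $\nu$ for each~$p$, and then $p^\nu\le\max(p^2,pY)\le x$. By~\ref{irho}, the number of such $n$ is
$$
\ll x\sum_p\min(p^{-2},Y^{-1})\ll\frac x{\log x}.
$$
By \ref{imert} and~\ref{imean}, the number of $n$ of kind~(\ref{igap}) is at most
$$
\sum_D\rho(D)\Bigl(\frac xD+1\Bigr)\ll(x+y)\frac{\log w_0}{\log x}\ll\frac x{(\log x)^{0.09}}.
$$
Since $\delta<0.09$, both bounds are $O(x\Phi(x))$.

\subsection{The Upper Bound: Factoring the Divisor}

Let $n\le x$ be of neither kind, and let $D\in(y,2y]$ divide $F(n)$. Let $\ell$ be the largest prime factor of $D$ not exceeding~$w$. It exists and exceeds~$w_0$, and $\ell^2\nmid F(n)$. Let $N$ be the power of~$2$ with $N<\ell\le2N$, so that $w_0/2<N<w$. Put
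$$
Z=N^{c/(2K+2)},\qquad z_i=Z^{1/2^i}\quad(i\ge2).
$$

Multiply together the prime powers exactly dividing $F(n)$, in increasing order of the primes, for as long as the product does not exceed~$Z$. Call this product~$a$, and let $p^\nu$ be the next prime power. It exists, with $p\le\ell$, because $\ell>Z$. Thus $a\le Z<ap^\nu$, all prime factors of $a$ are smaller than~$p$, and all prime factors of $F(n)/a$ are at least~$p$. Let $i\ge2$ be the least index with $z_i<p$.

If $i\ge3$, then $p\le z_i^2\le Z^{1/4}$. As $n$ is not of kind~(\ref{ipower}), we have $p^\nu\le\max(p,Y)\le Z^{1/4}$, and so $a>Z^{3/4}$. For the same reason $a\le\max(p,Y)^p$. Since $\log Z\gg(\log x)^{1/100}$, these two inequalities force $p\ge(\log x)^{1/200}$. In all cases, therefore,
\begin{equation}
\label{ezi}
z_i\ge(\log x)^{1/400},
\end{equation}
and $a$ belongs to the set $\cA_i$ defined by
$$
\cA_2=\{a: a\le Z\},\qquad\cA_i=\{a: Z^{3/4}<a\le Z,\ \pmax(a)\le z_i^2\}\quad(i\ge3).
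$$

For every $i\ge2$ satisfying~\eqref{ezi} we have
\begin{equation}
\label{eai}
\sum_{a\in\cA_i}\frac{\rho(a)\xi(a)\tau^+(a)}a\ll\exp(-2^{i-1})S(Z).
\end{equation}
For $i=2$ this is~\eqref{erankin} with $z=Z$. For $i\ge3$ it is~\eqref{erankin} with $z=z_i^2$, because then $a^{2/\log z}\ge\exp(2^{i-1})$ on $\cA_i$, and $S(z)\le S(Z)$.

Now write $D=a'b\ell$ with $a'=\gcd(D,a)$. The numbers $a$, $b$, $\ell$ are pairwise coprime, their product divides $F(n)$, and every prime up to $z_i$ that divides $F(n)$ divides~$a$. By the choice of~$\ell$,
\begin{equation}
\label{ebprimes}
\text{all prime factors of $b$ lie in }(z_i,2N]\cup(w,\infty).
\end{equation}
If $a'\in(2^{j-1},2^j]$, then
\begin{equation}
\label{ebrange}
\frac y{2^{j+1}N}<b<\frac{8y}{2^{j+1}N}.
\end{equation}

\subsection{The Upper Bound: Summation}

Fix $N$ and $i$ as above, and let $\cL$ be the set of all primes in $(N,2N]$. Let $\cW$ be the set of coprime pairs $(a,b)$ such that $a\in\cA_i$, the number $b$ satisfies~\eqref{ebprimes}, and \eqref{ebrange} holds for one of the $\tau^+(a)$ values of $j$ for which $a$ has a divisor in $(2^{j-1},2^j]$. For these pairs
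$$
abz_i^K\le4yZ^{K+1}/N=4yN^{c/2-1}\le xN^{c-1}.
$$
So Corollary~\ref{csieve} applies with $z=z_i$. By the previous subsection, every $n$ leading to these values of $N$ and $i$ occurs in one of the quadruples counted by~$R$.

Each interval~\eqref{ebrange} lies in $[x^{1/3},x]$. By \ref{imean} and~\ref{imert}, the sum of $\rho(b)/b$ over the $b$ in one such interval that satisfy~\eqref{ebprimes} is
$$
\ll\frac1{\log x}\exp\Biggl(\sum_{z_i<p\le2N}\frac{\rho(p)}p+\sum_{w<p\le x}\frac{\rho(p)}p\Biggr)\ll\frac{\log N}{\log x\,\log z_i}.
$$
Furthermore, $\sum_{\ell\in\cL}\rho(\ell)/\ell\ll1/\log N$. Using \eqref{ev}, \eqref{eai} and~\eqref{eorder}, we obtain
$$
X\ll\frac x{\log x\,(\log z_i)^2}\exp(-2^{i-1})S(Z)\ll4^i\exp(-2^{i-1})\,\frac{x\Phi(N)}{\log x}.
$$

It remains to sum the inequality $R\le2X+O(xN^{-c})$ over $i$ and~$N$. By~\eqref{ezi} there are $O((\log x)^2)$ pairs $(N,i)$, so the error terms contribute $O(xw_0^{-c}(\log x)^2)$, which is negligible. The series $\sum_i4^i\exp(-2^{i-1})$ converges, and by~\eqref{ephi} the main terms contribute
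$$
\ll\frac x{\log x}\sum_{w_0/2<2^j<w}\Phi(2^j)\ll x\Phi(x).
$$
Adding the two discarded sets, we arrive at~\eqref{eup}. The theorem is proved.\qed

\end{document}
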